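\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\O{{\cal O}}
\def\B{{\cal B}}
\def\T{{\cal T}}
\def\SH{{\cal SH}}
\def\Sg{\Sigma}
\def\om{\omega}
\def\ep{\epsilon}
\def\hb{\hfill\vrule height0.18cm width0.14cm}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}

\title{A linear lower bound for the number of symmetric\\ closed characteristics on convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $\Sg\subset\R^{2n}$ be a compact convex hypersurface with $\Sg=-\Sg$. We show that $\Sg$ carries more than $(5n+11)/16$ geometrically distinct symmetric closed characteristics, at least three if $n\ge3$, and at least $n/2+1$ if they are non-degenerate. The bound known before was two in every dimension. The conjectured bound $n$ follows for $n=3$.}
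\end{abstract}

\section{Introduction and main results}

Let $\SH(2n)$, $n\ge2$, be the set of compact $C^3$ hypersurfaces $\Sg=-\Sg$ in $\R^{2n}$ which bound a convex domain and have positive definite second fundamental form. Given $\Sg\in\SH(2n)$, let $H$ be the function, homogeneous of degree two, with $\Sg=H^{-1}(1/2)$. A {\it closed characteristic} $(\tau,y)$ is a solution of
\begin{equation}
\dot y=JH'(y),\qquad y(t)\in\Sg,\qquad y(\tau)=y(0), \label{1.1}
\end{equation}
where $J$ is the standard complex structure and $\tau>0$. It is {\it prime} if $\tau$ is the least period, and {\it symmetric} if $y(\R)=-y(\R)$. For a prime one, symmetry means $y(t+\tau/2)=-y(t)$ (cf.\ \cite{LLZ}). We write $\T_s(\Sg)$ for the set of symmetric closed characteristics, two being identified when they have the same image.

Every convex hypersurface in $\R^{2n}$ was long conjectured to carry $n$ closed characteristics. After the bounds $2$ (see \cite{EkH}) and $[n/2]+1$ of Y. Long and C. Zhu \cite{LoZ}, and the proof for $\SH(2n)$ by C. Liu, Long and Zhu \cite{LLZ}, this was settled for smooth hypersurfaces by E. \c Cineli, V. Ginzburg and B. G\"urel \cite{CGG1}. The symmetric counterpart was conjectured by W. Wang \cite{Wan}:
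\begin{equation}
{}^\#\T_s(\Sg)\ge n,\qquad\forall\,\Sg\in\SH(2n). \label{1.2}
\end{equation}
In 1984 M. Girardi \cite{Gir} found one symmetric closed characteristic, and $n$ under a pinching condition. Wang \cite{Wan} proved ${}^\#\T_s(\Sg)\ge2$. The bound two was extended to other cyclic symmetries by D. Zhang \cite{Zha}, and to dynamically convex hypersurfaces by H. Liu and L. Zhang \cite{LiZ} and by M. Abreu, H. Liu and L. Macarini \cite{ALM}. By \cite{CGG1}, (\ref{1.2}) holds if $\Sg$ is non-degenerate and has finitely many closed characteristics in all. However, finiteness of $\T_s(\Sg)$ does not imply the latter condition, as the ellipsoid in $\R^4$ with period ratio $1:2$ shows. To our knowledge, no general bound larger than two was known in any dimension.

Our main results are the following.

\st{Theorem 1.1.} {\it Every $\Sg\in\SH(2n)$ satisfies ${}^\#\T_s(\Sg)>\dfrac{5n+11}{16}$.}

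\st{Theorem 1.2.} {\it If $n\ge3$, every $\Sg\in\SH(2n)$ satisfies ${}^\#\T_s(\Sg)\ge3$. In particular (\ref{1.2}) is true for $n=3$.}

\st{Theorem 1.3.} {\it Let $\Sg\in\SH(2n)$. Suppose that $1$ is a Floquet multiplier of multiplicity exactly two for every iterate of every symmetric closed characteristic. Then ${}^\#\T_s(\Sg)\ge\frac n2+1$.}

\medskip
We do not prove (\ref{1.2}) for $n\ge4$; Remark 6.2 shows where the method stops.

Suppose $\T_s(\Sg)$ is finite. Adapting the combination of Smith theory and index recurrence used in \cite{CGG1}, we show that the sublevel sets of the dual action functional on anti-periodic loops are homology spheres over $\Z[1/2]$. This relates the periods of the symmetric closed characteristics to the $n$ rotation numbers of the shortest one. Only odd iterates occur, and identities such as
$$[k\theta+\tfrac12]=[k(2\theta-\tfrac12)+\tfrac12]+[k(\tfrac12-\theta)+\tfrac12]\qquad(k\ \hbox{odd},\ \theta\notin\Q)$$
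allow one period to imitate several rotation numbers. A similar obstacle to index arguments appears in \cite{CGG2}. Our new ingredient is a congruence between equivariant Euler classes, which is a form of the classical homotopy invariant of lens spaces. We evaluate it by the multiplication formula for factorials modulo large primes and obtain an exact formula, (\ref{5.3}) below, for the dimension $n$.

We denote by $\O$ the set of odd positive integers, by $[x]$ the integer part of $x$, and put $\{x\}=x-[x]$. Let $B(x)=\{x\}-\frac12$ for $x\notin\Z$ and $B(x)=0$ for $x\in\Z$. Counting functions take the mean of their one-sided limits at jumps. Thus for $\theta>0$ the counting function of $\frac1{2\theta}\O$ is
\begin{equation}
N_\theta(t)=t\theta-B(t\theta+\tfrac12). \label{1.3}
\end{equation}
A {\it Bohr set} is a set $\{T\in\N\,|\,{\rm dist}(T\lambda_i,\Z)<\delta,\ 1\le i\le m\}$, with $\lambda_i\in\R$ and $\delta>0$. It is infinite and has bounded gaps. We write $\Lambda=\Z[1/2]$, $\Z_{(p)}$ for the localization of $\Z$ at $p$, $\Z_k$ for the subgroup of order $k$ of $S^1$, and $u$ for the generator of $H^2_{S^1}({\rm pt};\Z)$.

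\section{A variational structure for symmetric closed characteristics}

From now on we fix $\Sg\in\SH(2n)$ and assume

\medskip\noindent(F) {\bf $\T_s(\Sg)$ consists of finitely many prime closed characteristics $(2a_j,y_j)$, $1\le j\le r$.}

\medskip\noindent
Here $r\ge1$ by \cite{Gir}. After a dilation we have $1=a_1\le a_2\le\dots\le a_r$.

Let $E=\{x\in W^{1,2}_{loc}(\R,\R^{2n})\,|\,x(t+1)=-x(t)\}$, with the norm of $\dot x$ in $L^2[0,1]$. Its elements are Fourier series $\sum_{m\,{\rm odd}}e^{m\pi Jt}x_m$. The group $S^1=\R/2\Z$ acts by translations, and every $x\ne0$ has an isotropy group of odd order. With $H^*$ the Fenchel transform of $H$, put
$$G(x)=\int_0^1H^*(-J\dot x)\,dt,\qquad A(x)=\frac12\int_0^1Jx\cdot\dot x\,dt,\qquad X^s=\{x\in E\,|\,G(x)<sA(x)\}.$$
The $X^s$ are the sublevel sets of the Clarke functional $G/A$ on $\{A>0\}$. The critical points of $G-sA$ are the solutions of $\dot x=sJH'(x)$ in $E$. Nonzero ones exist exactly when $s=ka_j$ with $k\in\O$, and up to translation and scaling they are $y_j(ka_jt)$. We denote this critical orbit by $y_j^k$. After a change of time, its formal Hessian is a positive multiple of
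\begin{equation}
\int_0^{ka_j}\left(H''(y_j)^{-1}J\dot\xi\cdot J\dot\xi+J\dot\xi\cdot\xi\right)dt,\qquad\xi(ka_j)=-\xi(0). \label{2.1}
\end{equation}
Let $i(y_j^k)$ be the index of (\ref{2.1}), $V(y_j^k)$ its negative space, viewed as a representation of $\Z_k$, and $\nu(y_j^k)+2$ its nullity. The summand $2$ accounts for $y_j$ and $\dot y_j$.

We use the usual saddle point reduction (cf.\ \cite{EkH}, \cite{Vit}, \cite[\S2]{Wan}) in homogeneous form.

\st{Lemma 2.1.} {\it For each $L>1$ there are a finite dimensional invariant subspace $E_L\subset E$ and an invariant $C^1$ function $\psi<L$ on an open subset of its unit sphere with the following properties.

(i) For $s<L$ the set $\{\psi\le s\}$ is compact, and the normalized projection $X^s\to\{\psi<s\}$ is an equivariant homotopy equivalence.

(ii) The critical orbits of $\psi$ are the $y_j^k$ with $ka_j<L$. They have value $ka_j$ and isotropy group $\Z_k$. Near them $\psi$ is $C^2$, and on a normal slice its Hessian has negative space $V(y_j^k)$ and nullity $\nu(y_j^k)$.}

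\st{Proof.} Let $E_L$ be spanned by the modes $0<m\le m_0$. On $E_L^\perp$ we have $A(x)\le\|x\|^2/(2\pi m_0)$. So if $m_0$ is large, $G-sA$ is strongly convex on each $\xi+E_L^\perp$ for $0\le s\le L$. Let $\xi+h_s(\xi)$ be its minimum point and $f_s(\xi)$ the minimum value. Then $f_s(\xi)$ is $C^1$ in $(s,\xi)$, homogeneous of degree two in $\xi$, and $\partial_sf_s(\xi)=-A(\xi+h_s(\xi))<0$ wherever $f_s(\xi)\le0$ and $\xi\ne0$. On $\{f_L<0\}$ define $\psi$ by $f_{\psi(\xi)}(\xi)=0$. The fibre of $X^s$ over $\xi$ is convex, and contains $\xi+h_s(\xi)$ if it is non-empty. This gives (i).

At a critical point $\dot x$ is continuous and nowhere zero. Hence the implicit function theorem in the space of $C^1$ loops shows that $h_s(\xi)$ is $C^2$ nearby. There $\psi''$ is a positive multiple of the restriction of $f_s''$, and $f_s''$ arises from (\ref{2.1}) by splitting off a positive definite summand. This gives (ii).\hb

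\medskip
We always take $L$ larger than the levels under consideration and identify $X^s$ with $\{\psi<s\}$. We write $s^\pm$ for regular values slightly above and below $s$.

\st{Lemma 2.2.} {\it (i) For $d\in\O$, the map $x(t)\mapsto x(dt)$ identifies $X^{s/d}$ with the fixed set of $\Z_d$ in $X^s$, on which $S^1$ acts through the $d$-th power map.

(ii) The inclusion $X^s\subset X^{s+3}$ is null-homotopic.}

\st{Proof.} The map in (i) multiplies $G$ by $d^2$ and $A$ by $d$, and its image in $E$ is the fixed set.

For (ii), rescale time to $[0,s]$ and represent a loop by its derivative $w$. Then $X^s$ becomes $\{w\in L^2[0,s]\,|\,\Phi(w)<0\}$, where
$$\Phi(w)=\int H^*(-Jw)\,dt-\frac12\iint_{t'<t}Jw(t')\cdot w(t)\,dt'dt.$$
Extending $w$ by zero to $[0,s']$, for $s\le s'\le s+3$, deforms the inclusion into the extension by zero to $[0,s+3]$. Let $w_0$ be the velocity of $y_1$, traversed once during $[s,s+3]$ instead of in time $2$. Then $\int w_0=0$ and $\Phi(w_0)=-1/3$. Hence $\Phi((1-\lambda)w+\lambda w_0)=(1-\lambda)^2\Phi(w)+\lambda^2\Phi(w_0)<0$ for $0\le\lambda\le1$.\hb

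\medskip
Let $(W,W^-)$ be an invariant Gromoll--Meyer pair of $y^k=y_j^k$. Its {\it critical modules} are $C_*(y^k;R)=H_*(W,W^-;R)$ and $C^*_{S^1}(y^k;R)=H^*_{S^1}(W,W^-;R)$. The corresponding groups of $(X^{s^+},X^{s^-})$ are the direct sums of the critical modules at level $s$. We call $y^k$ {\it visible} if $C^*_{S^1}(y^k;\Q)\ne0$. The next statement is the Gromoll--Meyer theory in our setting (cf.\ \cite{GrM}, \cite{Cha}, \cite[\S3]{WHL}).

\st{Proposition 2.3.} {\it Write $i=i(y^k)$ and $\nu=\nu(y^k)$.

(i) $C_*(y^k;\Z)$ is finitely generated, and $C_q(y^k;R)=0$ unless $i\le q\le i+\nu+1$.

(ii) If $g\,|\,k$ and $\nu(y^g)=\nu$, then $C_*(y^k;R)$ is $C_*(y^g;R)$ shifted in degree by $i-i(y^g)$. The same holds for $C^*_{S^1}$ with $R=\Q$ or $\Z_{(2)}$.

(iii) $C^q_{S^1}(y^k;\Z_{(2)})$ is zero for $q>i+\nu$, and is zero or $\Z_{(2)}$ for $q=i+\nu$.

(iv) If $\nu=0$, then $(W,W^-)$ is equivalent to the disc and sphere bundles of $S^1\times_{\Z_k}V(y^k)$, and $y^k$ is visible.}

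\st{Proof.} By the splitting lemma, $(W,W^-)$ is equivalent to the Thom pair of the bundle with fibre $V(y^k)$ over $S^1\times_{\Z_k}(Y,Y^-)$. Here $(Y,Y^-)$ is a Gromoll--Meyer pair on a characteristic submanifold, of dimension $\nu$. The bundle is orientable because $k$ is odd. So $C_*$ is the homology of a mapping torus of $(Y,Y^-)$, shifted by $i$. For $R=\Q$ or $\Z_{(2)}$, $C^*_{S^1}$ is $H^*(Y,Y^-;R)^{\Z_k}$ shifted by $i$. This gives (i) and (iv). It also gives (iii), since $H^\nu(Y,Y^-)$ vanishes except at a local maximum, where it is $R$. In (ii) the kernel of the Hessian is tangent to the fixed set of $\Z_{k/g}$. The characteristic submanifold can then be chosen in this set, and by Lemma 2.2 (i) it is one for $y^g$.\hb

\section{Index iteration theory for symmetric closed characteristics}

Fix $y=y_j$ and $a=a_j$. Since $H$ is even, $H''(y(t))$ has period $a$. Let $\gamma$ be the fundamental solution of $\dot\xi=JH''(y)\xi$ on $[0,a]$. For $|\om|=1$, let $\nu_\om$ and $e(\om)$ be the geometric and algebraic multiplicities of $\om$ as an eigenvalue of $\gamma(a)$. Let $i_\om$ be the Maslov-type $\om$-index of $\gamma$, and $S^\pm(\om)=\lim_{\ep\to0^+}i_{\om\exp(\pm\sqrt{-1}\ep)}-i_\om$ the splitting numbers. We use the following known facts (\cite[\S I.5]{Eke}, \cite[\S\S9.1, 9.2, 15.1]{Lon}, \cite[\S3]{Wan}).

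The complexification of (\ref{2.1}) splits over the subspaces $\xi(t+a)=\om\xi(t)$, $\om^k=-1$, on which it has index $i_\om$ and nullity $\nu_\om$. Thus
\begin{equation}
i(y^k)=\sum_{\om^k=-1}i_\om,\qquad\nu(y^k)+2=\sum_{\om^k=-1}\nu_\om. \label{3.1}
\end{equation}
The function $i_\om=i_{\bar\om}$ is locally constant off the spectrum of $\gamma(a)$, and
\begin{equation}
i_1\ge n,\qquad0\le S^\pm(\om)\le\nu_\om,\qquad\max\{S^+(-1),\ \nu_{-1}-S^+(-1)\}\le\tfrac12e(-1). \label{3.2}
\end{equation}
Moreover $i(y^k)$ and $i(y^k)+\nu(y^k)$ are non-decreasing in $k$, because extending $\dot\xi$ by zero preserves (\ref{2.1}).

Let $\alpha$ run over the numbers in $(0,\frac12)$ for which $\om=e^{2\pi\sqrt{-1}\alpha}$ is an eigenvalue. Put $\ep_\alpha=S^-(\om)-S^+(\om)$ and $i_*=i_{-1}+S^+(-1)$. By (\ref{3.2}),
\begin{equation}
i_*+\sum_\alpha\ep_\alpha=i_1+S^+(1)\ge n,\qquad\sum_\alpha|\ep_\alpha|\le n-\tfrac12e(-1), \label{3.3}
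\end{equation}
so $i_*\ge\frac12e(-1)$. Summing the step function $i_\om$ in (\ref{3.1}) gives
\begin{equation}
i(y^k)=ki_*+2\sum_\alpha\ep_\alpha N_\alpha(k)-\sigma(k),\qquad\sigma(k)=\frac12\sum_{\om^k=-1}(S^+(\om)+S^-(\om)). \label{3.4}
\end{equation}
In particular $i(y_j^k)-\rho_jka_j$ is bounded, where $\rho_j=(i_*+2\sum\ep_\alpha\alpha)/a_j$.

Call an odd integer $o>1$ an {\it order} of $y$ if $-\gamma(a)$ has an eigenvalue which is a primitive $o$-th root of unity. There are at most $n-1$ orders. Let $g(k)$ be the least common multiple of the orders dividing $k$. Then $\nu(y^k)$, $\sigma(k)$ and, up to a shift, the modules in Proposition 2.3 (ii) depend only on $g(k)$. We let $M$ be the least common multiple of the orders of all the $y_j$, so that these data depend only on $\gcd(k,M)$.

The ellipticity of the shortest symmetric orbit goes back to \cite{DDE}. We need the following precise form.

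\st{Lemma 3.1.} {\it There are numbers $\frac12=\theta_1\ge\theta_2\ge\dots\ge\theta_n>0$, exactly $\frac12e(-1)$ of them equal to $\frac12$, such that
$$i(y_1^k)=2\sum_{l=1}^nN_{\theta_l}(k)-\sigma(k),\qquad\forall\,k\in\O.$$
If $\gcd(k,M)=1$, then $V(y_1^k)$ is the sum of the complex lines with weights $m$, taken over all pairs $(l,m)$ with $m\in\O$ and $m<2k\theta_l$.}

\st{Proof.} The orbit $y_1$ is a minimum of $\psi$, so $i_{-1}=0$ and $i_*\le\frac12e(-1)$. By (\ref{3.3}) we get $i_*=\frac12e(-1)$, all $\ep_\alpha\ge0$, and $i_*+\sum\ep_\alpha=n$. List $\frac12$ with multiplicity $i_*$ and each $\alpha$ with multiplicity $\ep_\alpha$. The formula is then (\ref{3.4}). If $\gcd(k,M)=1$ and $m<k$ is in $\O$, then $\om=e^{\pi\sqrt{-1}m/k}$ is not an eigenvalue, and $i_\om={}^\#\{l\,|\,m<2k\theta_l\}$. The generator of $\Z_k$ acts on the corresponding subspace by $\om^2$, that is, with weight $m$.\hb

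\medskip
The next lemma is a version of the common index jump theorem of \cite{LoZ}.

\st{Lemma 3.2.} {\it There is a Bohr set $\B$ of multiples of $2M$ such that each $T\in\B$ is a regular value, and there are even integers $d_j$ with $|d_j-\rho_jT|<\frac12$ and
$$i(y_j^k)\ge d_j\quad\hbox{if }ka_j>T,\qquad i(y_j^k)+\nu(y_j^k)\le d_j-2\quad\hbox{if }ka_j<T.$$
Moreover $i(y_1^{T-1})=d_1-e(-1)$, and if $a_j>1$ then no iterate of $y_j$ has its value in $[T-1,T]$.}

\st{Proof.} Let $M'$ be a multiple of $2M$ and of the denominators of the rational $\alpha$ of all the $y_j$. Let $\B$ be defined by the numbers $1/(M'a_j)$ and $\alpha/a_j$, with $\delta$ small. For $T\in\B$ there are multiples $K_j$ of $M'$, with $K_1=T$, such that $K_ja_j$ is close to $T$ and each $K_j\alpha$ is close to an integer $m_\alpha$. Put $d_j=K_ji_*+2\sum\ep_\alpha m_\alpha$. We have $N_\alpha(K_j\pm1)=m_\alpha$ and $g(K_j\pm1)=1$. So (\ref{3.4}) gives
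$$i(y_j^{K_j\pm1})=d_j\pm i_*-S^+(-1),\qquad\nu(y_j^{K_j\pm1})=\nu_{-1}-2.$$
Now $i_*-S^+(-1)=i_{-1}\ge0$ and $\nu_{-1}-S^+(-1)\le\frac12e(-1)\le i_*$. This proves the inequalities for $k=K_j\pm1$, and monotonicity extends them to all $k$. For $y_1$ we have $i_*=S^+(-1)=\frac12e(-1)$. The last assertion holds because $(K_j\pm1)a_j$ is close to $T\pm a_j$.\hb

\section{Euler classes of the sublevel sets}

The following proposition and its proof are modelled on the theorem of \cite{CGG1} that the filtered symplectic homology of a dynamically convex flow with finitely many closed orbits is one-dimensional.

\st{Proposition 4.1.} {\it For all large $T\in\B$, $X^T$ is an integral homology sphere. For every regular value $s>1$, $X^s$ is a $\Lambda$-homology sphere of odd dimension.}

\st{Proof.} Suppose $\tilde H_q(X^T;\F)\ne0$ for some field $\F$. Choose regular values $s_1\in(T-4,T-3)$ and $s_2\in(T+3,T+4)$. By Lemma 2.2 (ii), this group injects into $H_q(X^T,X^{s_1})$ and is a quotient of $H_{q+1}(X^{s_2},X^T)$. So $C_q(y_j^k;\F)\ne0$ and $C_{q+1}(y_{j'}^{k'};\F)\ne0$ for two orbits with $s_1<ka_j<T<k'a_{j'}<s_2$. Both $q-\rho_jT$ and $q-\rho_{j'}T$ are bounded independently of $T$. For large $T$ we thus have $\rho_j=\rho_{j'}$ and $d_j=d_{j'}$. Proposition 2.3 (i) and Lemma 3.2 give $d_j\le q+1\le d_j$, so $q$ is odd. Hence $\tilde H_*(X^T;\Z)$ is free and lies in odd degrees.

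The ring $H^*_{S^1}(X^T;\Q)$ is finite dimensional. By the Gysin sequence, multiplication by $u$ is injective in odd degrees and surjective onto positive even degrees. So the ring is $\Q[u]/(u^N)$ for some $N$, and $\tilde H^*(X^T;\Q)\cong\ker u$ has rank one.

Let $I\ni s$ be an open interval of regular values, and $p$ an odd prime. For large $m$, the interval $p^mI$ contains a large $T\in\B$. By Lemma 2.2 (i), $X^s\simeq X^{T/p^m}$ is the fixed set of a $p$-group acting on a homology sphere. By Smith theory \cite[Ch.~III]{Bre} it is an $\F_p$-homology sphere. Its dimension is odd since $S^1$ acts without fixed points. As its homology is finitely generated and $p$ was arbitrary, the claim follows.\hb

\medskip
Write the dimension of $X^s$ as $2N(s)-1$. The Gysin sequence gives
\begin{equation}
H^*_{S^1}(X^s;\Lambda)=\Lambda[u]/(\chi(s)u^{N(s)}),\qquad\chi(s)\in\O, \label{4.1}
\end{equation}
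where the Euler class $\chi(s)u^{N(s)}$ is nonzero because all isotropy groups are finite. For $s<1$ we put $N(s)=0$ and $\chi(s)=1$.

\st{Proposition 4.2.} {\it (i) Each level $s$ contains at most one visible orbit, and $N$ is the counting function of the visible orbits. For a visible orbit at level $s$, $C^*_{S^1}(\,\cdot\,;\Q)$ is $\Q$, in degree $2N(s^-)$. In particular $a_j>1$ for $j\ge2$.

(ii) For regular $s$ and an odd prime $p$, the exponent of $p$ in $\chi(s)$ is $\sum_{m\ge1}N(s/p^m)$.}

\st{Proof.} Over $\Q$, the class $u$ vanishes near the critical orbits at level $s$. The Lusternik--Schnirelmann argument gives $N(s^-)\le N(s^+)\le N(s^-)+1$. Then (i) follows from (\ref{4.1}) and the exact sequence of $(X^{s^+},X^{s^-})$, since every minimum is visible.

Outside the fixed set of $\Z_p$ all isotropy groups have order prime to $p$. So restriction to this fixed set is an isomorphism on $H^q_{S^1}(\,\cdot\,;\Z_{(p)})$ for large $q$. By Lemma 2.2 (i), the fixed set has Euler class $\chi(s/p)(pu)^{N(s/p)}$. Hence $\chi(s)$ and $p^{N(s/p)}\chi(s/p)$ contain the same power of $p$, and (ii) follows by induction.\hb

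\medskip
By M\"obius inversion there are integers $c_{j,d}$, for $d\,|\,M$, such that $\sum_{d|k}c_{j,d}$ is $1$ if $y_j^k$ is visible and $0$ otherwise. Then $N=\sum_{j,d}c_{j,d}N_{1/(2da_j)}$. Define a finitely supported function $c$ on $(0,\frac12]$, and a function $\Delta$, by
\begin{equation}
c=\sum_{j,d}c_{j,d}\,\delta_{1/(2da_j)}-\sum_{l=1}^n\delta_{\theta_l},\qquad\Delta(t)=N(t)-\sum_{l=1}^nN_{\theta_l}(t)=\sum_\theta c(\theta)N_\theta(t). \label{4.2}
\end{equation}
We have $\sum c(\theta)=r_0-n$, where $r_0={}^\#\{j\,|\,y_j^M\hbox{ is visible}\}\le r$.

\st{Lemma 4.3.} {\it We have $\sum c(\theta)\theta=0$, and $\Delta(k)=0$ for all $k\in\O$ such that $\gcd(k,M)$ is $1$ or a prime power. Moreover $\theta_2<\frac12$, $c(\frac12)=0$, and $\nu(y_1^k)=0$ if $\gcd(k,M)=1$.}

\st{Proof.} Let $g\,|\,M$ be a power of an odd prime $p$, possibly $g=1$. The fixed set of $\Z_g$ in a Gromoll--Meyer pair of $y_1^g$ is one for the minimum $y_1$, and so has the homology of a circle. Smith theory gives $C_*(y_1^g;\F_p)\ne0$. Hence $C_*(y_1^k;\Lambda)\ne0$ for all $k\in\O$ with $\gcd(k,M)=g$.

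This module is a direct summand of $H_*(X^{k^+},X^{k^-};\Lambda)$, and has Euler characteristic zero. If $N$ jumps at $k$, the latter group is $\Lambda$ in each of the degrees $2N(k)-1$ and $2N(k)$. Otherwise it is a torsion group in degree $2N(k)-1$. In both cases the lowest nonzero degree of $C_*(y_1^k;\Lambda)$ is $2N(k)-1$. By Proposition 2.3 (ii) and Lemma 3.1, $\Delta(k)$ is therefore constant on the set $\gcd(k,M)=g$. Then (\ref{1.3}) gives $\sum c(\theta)\theta=0$ and
\begin{equation}
\Delta(t)=-\sum c(\theta)B(t\theta+\tfrac12). \label{4.3}
\end{equation}
Take a large multiple $K$ of $2M$ such that, on the support of $c$, $K\theta$ is an integer for rational $\theta$ and is very close to one for irrational $\theta$. Since $B$ is odd, $\Delta(K-g)$ is as close as we like to $-\Delta(g)$. So the constant is zero. Finally $0=\Delta(1)=\frac12-\frac14e(-1)$ gives $e(-1)=2$, which implies the remaining assertions.\hb

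\medskip
Let $k\in\O$ be prime to $M$. Then $y_1^k$ is non-degenerate of index $2N$, where $N=N(k^-)$. Let $U_k\in H^{2N}_{S^1}(X^{k^+},X^{k^-};\Z)$ be the Thom class of its negative bundle. By (\ref{4.1}), this group with coefficients in $\Lambda$ is identified with $\Lambda\chi(k^-)u^N$, and it has $\Lambda U_k$ as a direct summand. So there is an integer $v(k)$ such that
\begin{equation}
U_k\longmapsto\pm2^{v(k)}\chi(k^-)u^N\quad\hbox{in }H^{2N}_{S^1}(X^{k^+};\Lambda). \label{4.4}
\end{equation}

\st{Lemma 4.4.} {\it The function $v$ is bounded, $v(1)=0$, and $v(T-1)=0$ for all large $T\in\B$. If $\nu(y_j^k)=0$ for all $j$ and $k$, then $v\equiv0$.}

\st{Proof.} Clearly $v(1)=0$. Write $h^*=H^*_{S^1}(\,\cdot\,;\Z_{(2)})$. It vanishes in high degrees on sublevel sets, because all isotropy groups have odd order. So $h^*(X^T)=\Z_{(2)}[u]/(u^{N(T)})$ for large $T\in\B$, by Proposition 4.1.

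Let $T<k<T'$, with $T,T'$ large consecutive elements of $\B$. The number of critical orbits between these levels is bounded. By Proposition 2.3 (ii), the torsion in their modules $C^*_{S^1}(\,\cdot\,;\Z_{(2)})$ has bounded order. Apart from $\Z_{(2)}U_k$, these modules are finite in degrees $2N$ and $2N+1$, by Proposition 4.2 (i). The exact sequences of triples show that both maps in
$$\Z_{(2)}U_k\longrightarrow h^{2N}(X^{k^+},X^T)\longleftarrow h^{2N}(X^{T'},X^T)=\Z_{(2)}u^N$$
have cokernels of bounded order. Rationally the middle group is $\Q u^N$, so $v$ is bounded. If all nullities vanish there is no torsion. The same argument, with $X^T$ replaced by $\emptyset$, then gives $v(k)=0$.

Now let $k=T-1$ with $T\in\B$ large. By Lemma 3.2, $X^{k^+}\simeq X^T$, the only orbit at level $k$ is $y_1^k$, and $2N=d_1-2$. It suffices to show that $u^N=0$ in $h^*(X^{k^-})$, for then $U_k$ maps onto a generator of $\Z_{(2)}u^N$. We have $u^N=0$ on $X^{T''}$, where $T''$ precedes $T$ in $\B$. If the claim fails, some $y_j^m$ with $T''<ma_j<k$ has $C^{2N}_{S^1}(y_j^m;\Z_{(2)})\ne0$. As $T-T''$ is bounded and $T$ is large, $\rho_j=\rho_1$ and $d_j=d_1$. Thus $i(y_j^m)+\nu(y_j^m)\le2N$, and by Proposition 2.3 (iii) $y_j^m$ is visible in degree $2N$. So is $y_1^k$, contrary to Proposition 4.2 (i).\hb

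\medskip
For an odd prime $q$, let $G_q$ be the quotient of $\F_q^\times$ by $\{z\,|\,z^4=1\}$. For $m\in\Z$ let $\Gamma_q(m)\in G_q$ be the class of $\bar m!$, where $\bar m\in\{0,\dots,q-1\}$ is the residue of $m$. By Wilson's theorem, for $m\ge0$ this is the product of the integers in $[1,m]$ prime to $q$, and
\begin{equation}
\Gamma_q(m)\Gamma_q(-1-m)=1,\qquad\Gamma_q(\tfrac{q-1}2)=1. \label{4.5}
\end{equation}

\st{Proposition 4.5.} {\it Let $k=qk'\in\O$ be prime to $M$, with $q$ a prime. Then}
$$2^{v(k)-v(k')}=\prod_\theta\Gamma_q\big([k(\tfrac12-\theta)]\big)^{c(\theta)}\qquad\hbox{\it in }G_q.$$

\st{Proof.} Put $N=N(k^-)$ and $N'=N(k'^-)<N$. Let $D_\theta$ be the product of the $m\in\O$ with $m<2k\theta$ and $q\nmid m$. The fixed set of $\Z_q$ in $(X^{k^+},X^{k^-})$ is $(X^{k'^+},X^{k'^-})$. The restriction of $U_k$ to it is the pull-back of $U_{k'}$ under the $q$-th power map, multiplied by the Euler class of the part of $V(y_1^k)$ moved by $\Z_q$. By Lemma 3.1 this Euler class is $\pm\prod_lD_{\theta_l}\,u^{N-N'}$. Applying (\ref{4.4}) to $k$ and $k'$ we obtain
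$$2^{v(k)}\chi(k^-)u^N=\pm2^{v(k')}\chi(k'^-)\,q^{N'}\prod_lD_{\theta_l}\,u^N\quad\hbox{in }\Lambda[u]/\big(\chi(k'^+)(qu)^{N'+1}\big).$$
Since $\chi(k'^-)$ divides $\chi(k'^+)$, it follows that
\begin{equation}
2^{v(k)-v(k')}\frac{\chi(k^-)}{q^{N'}\chi(k'^-)}\equiv\pm\prod_lD_{\theta_l}\pmod q. \label{4.6}
\end{equation}
Comparing prime factorizations, Proposition 4.2 (ii) says that $\chi(s)$ is the product of all $m\in\O$ with $mda_j<s$, taken over $(j,d)$ with exponents $c_{j,d}$. So the fraction in (\ref{4.6}) equals $\prod_{j,d}D_{1/(2da_j)}^{c_{j,d}}$, and $2^{v(k)-v(k')}\prod D_\theta^{c(\theta)}=1$ in $G_q$.

In $D_\theta$ substitute $m=k-2m'$, where $k(\frac12-\theta)<m'<k/2$. As $m\equiv-2m'$ modulo $q$, we get $D_\theta=2^{e_\theta}\Gamma_q([k(\frac12-\theta)])^{-1}$ in $G_q$, where $e_\theta$ is the number of factors. Finally $\sum c(\theta)e_\theta=(N-\frac12i(y_1^k))-(N'-\frac12i(y_1^{k'}))=0$.\hb

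\section{Two identities for the periods}

We first solve the congruences of Proposition 4.5. For $\beta\in\R/\Z$ and $d\in\N$, call $\delta_\beta+\delta_{-\beta}$ a {\it reflection relation}, and $R_d(\beta)=\delta_\beta-\sum_{d\alpha=\beta}\delta_\alpha$ a {\it distribution relation}. Each $R_d$ is a sum of relations $R_p$ with $p$ prime. The function $B(k\beta)$ annihilates all reflection relations, and also $R_d$ if $\gcd(k,d)=1$. We use the following converse, due to N. Koblitz and A. Ogus \cite{KoO}: {\it if $c:\frac1m\Z/\Z\to\Q$ satisfies $\sum c(\beta)B(k\beta)=0$ for all $k$ prime to $m$, then $c$ is a rational combination of reflection and distribution relations.}

\st{Proposition 5.1.} {\it Let $c:\R/\Z\to\Z$ have finite support, let $Q\in2\N$, and let $v$ be a bounded integer-valued function on the positive integers prime to $Q$. Assume:

(a) $\sum c(\beta)B(k\beta)=0$ for all $k$ prime to $Q$;

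(b) $2^{v(k)-v(k')}=\prod\Gamma_q([k\beta])^{c(\beta)}$ in $G_q$ whenever $k=qk'$ is prime to $Q$ and $q$ is a prime;

(c) $v(1)=0$, and $v(T-1)=0$ for all large $T$ in a Bohr set of multiples of $Q$.

\noindent Let $\phi$ be an odd real function on $\R/\Z$ such that, for each prime $p$, $\phi(\beta)-\sum_{p\alpha=\beta}\phi(\alpha)$ is a constant multiple of $B(\beta)$. Then $\sum c(\beta)\phi(\beta)=0$.}

\st{Proof.} We enlarge $Q$ freely, so that it is divisible by the finitely many primes and denominators which occur in Step 1.

{\bf Step 1.} {\it There are $e\in\N$, $n_i\in\Z$, primes $p_i$ and $\beta_i\in[0,1)$ such that}
\begin{equation}
ec=\sum_in_iR_{p_i}(\beta_i)\quad\hbox{\it modulo reflection relations.} \label{5.1}
\end{equation}
Choose $\lambda\in\R^t$, with $1,\lambda_1,\dots,\lambda_t$ rationally independent, such that each point of the support has the form $b+w\cdot\lambda$, with $b\in\Q$ and $w\in\Z^t$. Using the relations, replace $c$ by a function $c'$ for which every nonzero $w$ is primitive and has positive first nonzero entry. Then $c'$ satisfies (a). For $k\equiv1$ modulo $Q$, the points $k\lambda$ are dense in $\R^t/\Z^t$. So the function $z\mapsto\sum c'(b+w\cdot\lambda)B(b+w\cdot z)$ vanishes off the hypersurfaces $b+w\cdot z\in\Z$. These are connected and distinct for distinct points with $w\ne0$. The jump across each of them is the corresponding value of $c'$, up to sign, so this value is zero. Thus $c'$ is supported in $\Q/\Z$, and the theorem of Koblitz and Ogus gives (\ref{5.1}). Note that $\beta_i=b_i+w_i\cdot\lambda$ with $b_i\in\Q$ and $w_i\in\Z^t$.

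{\bf Step 2.} {\it For $k=qk'$ as in (b),}
\begin{equation}
2^{e(v(k)-v(k'))}=\prod_ip_i^{\,n_i([k\beta_i]-[k'\beta_i])}\qquad\hbox{\it in }G_q. \label{5.2}
\end{equation}
At the points in question, $k\beta$ is an integer only if $\beta$ is. So by (\ref{4.5}), $\beta\mapsto\Gamma_q([k\beta])$ annihilates the reflection relations. Let $p\nmid k$ and $\beta\in[0,1)$. The map $(h,m)\mapsto pm-kh$ is a bijection from the pairs with $0\le h<p$ and $kh/p<m\le k(h+\beta)/p$ onto the integers in $(0,k\beta]$. Modulo $q$ it multiplies $m$ by $p$. Exactly $[k\beta]-[k'\beta]$ of these integers are prime to $q$, and $\prod_h\Gamma_q([kh/p])=1$ by (\ref{4.5}). Hence
$$\Gamma_q([k\beta])=p^{[k\beta]-[k'\beta]}\prod_{h=0}^{p-1}\Gamma_q([k(h+\beta)/p]),$$
and (\ref{5.2}) follows from (b) and (\ref{5.1}).

{\bf Step 3.} {\it Each $\xi_p=\sum_{p_i=p}n_i\beta_i$ is rational.} Otherwise there is a standard basis vector $\varepsilon$ of $\Z^t$ with $P=\prod_ip_i^{n_iw_i\cdot\varepsilon}\ne1$. Let $C$ be the number of possible differences of two values of $v$, and let $q$ be a large prime. For $h=0,\dots,C$ choose $k'\equiv1$ modulo $Q$ with $k'\lambda$ very close to $\lambda+h\varepsilon/q$ in $\R^t/\Z^t$, and put $k=qk'$. Then
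$$[k\beta_i]-[k'\beta_i]\equiv[q\{k'\beta_i\}]=[q\beta_i]+hw_i\cdot\varepsilon\pmod{q-1}.$$
So the right side of (\ref{5.2}) is a constant times $P^h$. Two values of $h$ give the same left side. Therefore $P^{4h}\equiv1$ modulo $q$ for some $1\le h\le C$, which is false for large $q$.

{\bf Step 4.} After multiplying (\ref{5.1}) by an integer, we may assume that all $\xi_p\in\Z$. Then $f_p(k)=\sum_{p_i=p}n_i\{k\beta_i\}$ is a bounded integer-valued function. Since $q-1$ divides $k-k'$, (\ref{5.2}) says that the rational number
$$2^{e(v(k)-v(k'))}\prod_pp^{f_p(k)-f_p(k')}$$
is trivial in $G_q$. It ranges over a finite set of positive rationals, so it equals $1$ once $q$ exceeds some $q_0>Q$. Thus $ev+f_2$ and the $f_p$, $p$ odd, do not change when their argument is multiplied by a prime larger than $q_0$.

Take $T$ as in (c), divisible by $q_0!$ and with all $T\beta_i$ very close to integers. All prime factors of $T-1$ exceed $q_0$, so $f_p(T-1)=f_p(1)$ for every $p$. On the other hand, $f_p(T-1)-f_p(1)$ is as close as we like to $-2\sum_{p_i=p}n_iB(\beta_i)$. Hence $\sum_{p_i=p}n_iB(\beta_i)=0$ for every $p$, and pairing (\ref{5.1}) with $\phi$ finishes the proof.\hb

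\medskip
We return to the function $c$ of (\ref{4.2}). Let $S^*$ be the set of values of the visible iterates of $y_2,\dots,y_r$. Let $S'$ be the union, with multiplicities, of the progressions $\frac1{2\theta_l}\O$, $l\ge2$, and of the set of $k\in\O$ for which $y_1^k$ is not visible. With $N^*$ and $N'$ their counting functions, $\Delta=N^*-N'$. Put
$$f(s)=\log\frac{s+1}{s-1}-\frac2s=\sum_{m\ge1}\frac2{(2m+1)s^{2m+1}}\quad(s>1),\qquad f(S)=\sum_{s\in S}f(s).$$

\st{Theorem 5.2.} {\it Under (F) we have $f(S^*)=f(S')$ and}
\begin{equation}
n-r_0=\sum_{h\ge1}2^{1-h}\Delta(2^h). \label{5.3}
\end{equation}

\st{Proof.} Put $\tilde c(\frac12-\theta)=c(\theta)$, a function on $\R/\Z$. For odd $k$, (\ref{4.3}) reads $\Delta(k)=\sum\tilde c(\beta)B(k\beta)$. By Lemmas 4.3, 4.4 and Proposition 4.5, Proposition 5.1 applies to $\tilde c$ with $Q=2M$. We use it for two functions. The first is
\begin{equation}
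\phi_1(\beta)=\sum_{h\ge1}2^{-h}B(2^h\beta),\qquad\hbox{which satisfies}\quad\phi_1(\beta)-\sum_{2\alpha=\beta}\phi_1(\alpha)=-B(\beta) \label{5.4}
\end{equation}
and annihilates $R_p$ for odd $p$. As $\phi_1(\frac12-\theta)=-\phi_1(\theta)$, we get $\sum c(\theta)\phi_1(\theta)=0$. From $B(2x)=B(x)+B(x+\frac12)$ we have
$$\phi_1(\theta)=\theta-\tfrac12+\sum_{h\ge0}2^{-h}B(2^h\theta+\tfrac12),\qquad0<\theta\le\tfrac12.$$
Now (\ref{5.3}) follows from (\ref{4.3}), $\Delta(1)=0$, $\sum c(\theta)\theta=0$ and $\sum c(\theta)=r_0-n$.

The second is $\phi_2(\beta)=\log\Gamma(\beta)-\log\Gamma(1-\beta)$ for $0<\beta<1$, with $\phi_2(0)=0$. By the Gauss multiplication formula, its value on $R_p(\beta)$ is $2B(\beta)\log p$. By the Weierstrass product, $\phi_2(\frac12-\theta)-f(\frac1{2\theta}\O)$ is a constant multiple of $\theta$ for $0<\theta<\frac12$. Since $c(\frac12)=0$ and $\sum c(\theta)\theta=0$, we obtain $f(S^*)=f(S')$.\hb

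\section{Proofs of the main theorems}

All three theorems are trivial if $\T_s(\Sg)$ is infinite, so we assume (F).

\st{Proof of Theorem 1.1.} Let $k_1=1$, and for $h\ge2$ let $k_h$ be the largest prime below $2^h$. Put $\ell_h=2^h-k_h$, an odd number. By Lemma 4.3, $\Delta(k_h)=0$. For $j\ge2$ the values of the odd iterates of $y_j$ are more than $2$ apart, so at most $(\ell_h+1)/2$ of them lie in $[k_h,2^h]$. Since $N'$ is non-decreasing,
\begin{equation}
\Delta(2^h)\le N^*(2^h)-N^*(k_h)\le(r-1)\frac{\ell_h+1}2. \label{6.1}
\end{equation}
The numbers $\ell_1,\dots,\ell_{16}$ are
$$1,\ 1,\ 1,\ 3,\ 1,\ 3,\ 1,\ 5,\ 3,\ 3,\ 9,\ 3,\ 1,\ 3,\ 19,\ 15,$$
so $\sum_{h=4}^{16}2^{-h}\ell_h<0.31$. By \cite[Proposition 5.4]{Dus}, for $x\ge89693$ there is a prime in $(x,\,x+x/\log^3x]$. Hence $2^{-h}\ell_h\le((h-1)\log2)^{-3}$ for $h\ge17$, and these terms sum to less than $0.01$. Therefore
\begin{equation}
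\sum_{h\ge4}2^{-h}(\ell_h+1)<\frac9{20},\qquad\sum_{h\ge1}2^{-h}(\ell_h+1)<\frac{11}5. \label{6.2}
\end{equation}
By (\ref{5.3}) and (\ref{6.1}), $n-r\le(r-1)\sum2^{-h}(\ell_h+1)$. As $n\ge2$, this forces $r\ge2$, and then $n-1<\frac{16}5(r-1)$.\hb

\st{Proof of Theorem 1.2.} Suppose $r=2$ and $n\ge3$, and write $a=a_2$. By Theorem 1.1, $n\le4$.

For a subset $S$ of a progression $b\O$, which is periodic in it, let $d(S)$ be its density, normalized by $d(b\O)=1/b$. Call $f(S)/d(S)$ its {\it ratio}, and let $R(b)$ be the ratio of $b\O$. The series for $f$ shows that
\begin{equation}
R(b')\le(b/b')^2R(b)\qquad\hbox{for }b'\ge b>1. \label{6.3}
\end{equation}
By Lemma 4.3 and Theorem 5.2, $d(S^*)=d(S')$ and $f(S^*)=f(S')$.

For $g>1$, call $\{ka_j\,|\,k\in\O,\ g(k)=g\}$ a {\it class} of $y_j$, if it is non-empty. Its iterates are all visible or all invisible, and its least element is $s=ga_j\ge3a_j$. It is obtained from $s\O$ by removing at most $n-2$ progressions $so\O$ with $o\ge3$ odd. So its density is at least $\frac2{3s}$ if $n=3$, and at least $(1-\frac13-\frac15)\frac1s$ if $n=4$. Its ratio is thus at most $\frac32R(s)$, respectively $\frac{15}7R(s)$.

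\st{Case 1.} {\it $y_2$ is visible and $a\le2$.}

Both $f$ and $d$ take the same value on $a\O$ as on the union of the following pieces: the $n-1\ge2$ progressions $b_l\O$, where $b_l=1/(2\theta_l)$ and $l\ge2$, and the invisible classes of $y_1$ and $y_2$. Comparing densities gives $b_l>a$, so $R(b_l)<R(a)$. Each class has least element $s\ge3\ge\frac32a$, so by (\ref{6.3}) its ratio is at most $\frac{15}7\cdot\frac49R(a)<R(a)$. Thus every piece has a smaller ratio than $a\O$, a contradiction.

\st{Case 2.} {\it $S^*$ does not meet $[1,2]$.}

Then $\Delta(2)\le0$. By (\ref{5.3}), (\ref{6.1}) and (\ref{6.2}),
$$1\le n-r_0<\tfrac12\Delta(4)+\tfrac14\Delta(8)+\tfrac9{20},$$
where $\Delta(4)$ and $\Delta(8)$ lie in $\frac12\Z$ and are at most $1$. Hence $n=3$, $r_0=2$, $\Delta(4)=1$ and $\Delta(8)>0$. By (\ref{6.1}), $S^*$ meets both $(3,4)$ and $[7,8]$. This is possible only if the two points are $3a$ and $7a$. So $a\le\frac87$, the orbits $y_2^3$ and $y_2^7$ are visible, and $y_2$ is not.

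Consequently $3$ and $7$ are orders of $y_2$, and there are no others since $n=3$. As $r_0=2$, $y_2^{21}$ is visible too. Thus $S^*=3a\O\cup7a\O$ has density $\frac3{7a}$, and its ratio is at least $\frac79R(3a)$.

On the other hand $N'(4)=N^*(4)-\Delta(4)=0$. So $b_l>4$ for $l\ge2$, and each invisible class of $y_1$ has least element at least $5$. As $3a\le\frac{24}7$, (\ref{6.3}) bounds the ratios of these pieces of $S'$ by $(\frac67)^2R(3a)$ and $\frac32(\frac{24}{35})^2R(3a)$ respectively. Both are less than $\frac79R(3a)$, a contradiction.\hb

\medskip
For the last theorem we need one more lemma.

\st{Lemma 6.1.} {\it Let $c:\R/\Z\to\Z$ be odd and finitely supported, with $\sum c(\beta)B(k\beta)=0$ for all $k\in\O$. Then $c(\beta)=x(\beta)-x(2\beta)$ for an odd, finitely supported $x:\R/\Z\to\Z$.}

\st{Proof.} By Davenport's theorem \cite{Dav}, $\sum_{m\ge1}\mu(m)B(mt)/m$ converges uniformly to $-\sin(2\pi t)/\pi$, where $\mu$ is the M\"obius function. Separating the even $m$ and iterating, we find that the same sum over $m\in\O$ equals $-\sum_{h\ge0}2^{-h}\sin(2^{h+1}\pi t)/\pi$. Let $x'=\sum_{h\ge0}2^{-h}(2^h)_*c$, where $(2^h)_*$ is the push-forward under multiplication by $2^h$. By the hypothesis, this odd summable function has vanishing Fourier coefficients at all odd frequencies. So $x'(\beta+\frac12)=x'(\beta)$, and $x(\beta)=-x'(\beta/2)$ is well defined, odd and summable. The equation $c=x'-\frac12\,2_*x'$ becomes $c(\beta)=x(\beta)-x(2\beta)$. For $\beta\in(0,1)$ it gives $x(\beta)=-\sum_{h\ge1}c(\beta/2^h)\in\Z$. Being summable, $x$ has finite support.\hb

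\st{Proof of Theorem 1.3.} Now all nullities vanish, $M=1$, every orbit is visible, and $v\equiv0$. The function $\tilde c$ is supported in $(0,\frac12)$. It is the sum of the $r-1$ point masses at $\frac12-\frac1{2a_j}$, $j\ge2$, minus the sum of the $n-1$ point masses at $\frac12-\theta_l$, $l\ge2$. Extend it to an odd function.

By Lemmas 4.3 and 6.1, $\tilde c(\beta)=x(\beta)-x(2\beta)$. For any $k\in\O$, Proposition 5.1 applies, with $Q=2$ and $v=0$, to the push-forward of $\tilde c|_{(0,1/2)}$ under multiplication by $k$. So $\sum\tilde c(\beta)\phi_1(k\beta)=0$, which by (\ref{5.4}) means
\begin{equation}
\sum x(\beta)B(k\beta)=0,\qquad\forall\,k\in\O. \label{6.4}
\end{equation}
By Lemma 6.1 again, $x(\beta)=z(\beta)-z(2\beta)$ with $z$ odd and finitely supported.

Define an odd function $\phi$ as follows. On $[\frac14,\frac12)$ let $\phi=1$. For $0<\beta<\frac14$ choose $h$ with $2^h\beta\in[\frac14,\frac12)$, and let $\phi(\beta)=1,\frac32$ or $2$ according as $2^h\beta$ is less than, equal to or greater than $\frac13$. For $0<\beta<\frac12$ we have
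$$\phi(\beta)-\phi(\tfrac\beta2)-\phi(\tfrac\beta2+\tfrac12)=B(3\beta)-3B(\beta),$$
both sides being $1,\frac12$ or $0$ according as $\beta$ is less than, equal to or greater than $\frac13$. By (\ref{6.4}), $\sum\tilde c(\beta)\phi(\beta)=0$. Hence
$$n-1\le\sum_{l\ge2}\phi(\tfrac12-\theta_l)=\sum_{j\ge2}\phi(\tfrac12-\tfrac1{2a_j})\le2(r-1).$$

It remains to exclude $n-1=2(r-1)$. In that case $x\ne0$, and on $(0,\frac12)$ the function $\tilde c$ is positive only where $\phi=2$ and negative only where $\phi=1$. By (\ref{6.4}) with $k=1$, $x$ takes a positive value in $(0,\frac12)$. Let $\beta$ be the least point where it does, and put $\beta'=\frac12-\frac\beta2\in(\frac14,\frac12)$. Then $x(\beta')+x(\beta)=\tilde c(\beta')\le0$, so $x(\beta')<0$. But
$$\sum_{h\ge0}x(\beta'/2^h)=-z(2\beta')=z(\beta)=-\sum_{h\ge1}x(\beta/2^h)\ge0.$$
So the sequence $x(\beta'/2^h)$ starts negative, takes a positive value, and is eventually zero. Therefore $\tilde c$ takes both signs on $\{\beta'/2^h\,|\,h\ge1\}$, where $\phi$ is constant. This contradiction gives $n\le2r-2$.\hb

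\st{Remark 6.2.} The relations obtained here at the shortest orbit do not imply (\ref{1.2}). Take an irrational $\beta\in(\frac14,\frac12)$, let $z$ be the odd function equal to $-1$ at $\beta$ and $\beta/2$ and to $0$ elsewhere in $(0,\frac12)$, and define $x$ and $\tilde c$ from $z$ as above. Then $\sum\tilde c(\alpha)B(k\alpha)=0$ and (\ref{6.4}) hold for all $k\in\O$, while $\tilde c$ corresponds to $n=8$ and $r=6$. We do not know whether a hypersurface can realize such data.

\end{document}
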